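\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand\Pr{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\Z{\mathbb Z}
\newcommand\eps{\varepsilon}
\newcommand\cG{\mathcal G}
\newcommand\hZs{(\frac12\Z)^2}

\begin{document}
\title{Self-duality and percolation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bollob\'as and Riordan extended the Harris--Kesten Theorem to bond percolation
on $\Z^2$ in which each edge is decided by a weighted majority of independent
bits, the weights having finite support and the symmetries of the square.
We show that the theorem holds for every non-degenerate self-dual model that is
an increasing, translation-equivariant function of independent bits. No
rotation or reflection symmetry is needed, and nothing is assumed about the
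range of dependence or the rate of mixing. Below the critical point, the size
of a cluster has a polynomial tail bound, with exponent of the best possible
order.
\end{abstract}

\section{Introduction}

In~\cite{BR}, Bollob\'as and Riordan applied sharp-threshold methods to
percolation models with dependent edges. Their model on $\Z^2$ attaches
independent signs $v_x$ to the points of $\hZs$, each equal to $+1$ with
probability $p$, and opens the edge with midpoint $m$ if
\begin{equation}\label{maj}
 \sum_x a_xv_{m+x}>0.
\end{equation}
The weights $a_x$ are non-negative integers chosen so that ties are
impossible; they have finite support and all the symmetries of the square.
Theorem~17 of~\cite{BR} states that there is percolation for $p>1/2$, and
exponential decay of the cluster size for $p<1/2$. This extends the theorem of
Harris~\cite{Harris} and Kesten~\cite{Kesten} for independent edges. Here we
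show that the critical probability remains $1/2$ if~\eqref{maj} is replaced by
an arbitrary increasing rule that treats the two signs alike.

The remainder of this section contains the definitions, the main result and an
account of earlier work. Section~\ref{s_prelim} lists the results we quote. Our
two main tools are a sharp-threshold lemma, proved in Section~\ref{s_sharp},
and a weak Russo--Seymour--Welsh (RSW) theorem, proved in Section~\ref{s_rsw}.
They are combined in Section~\ref{s_main}. The examples in Section~\ref{s_ex}
show that our tail bound cannot be essentially improved, and that without
self-duality there need be no single critical point.

A {\em plane lattice} is a connected graph $L$, drawn in the plane with
polygonal edges, such that the drawing is invariant under translation by
integer vectors and each bounded set meets only finitely many edges. We draw
the dual lattice $L^*$ in the same way. Given a configuration
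$\omega\in\{0,1\}^{E(L)}$, the dual configuration $\omega^*$ consists of the
edges of $L^*$ that cross closed edges of $L$; we call these {\em dual-open}.

A {\em monotone model} on $L$ consists of a countable set $I$ on which $\Z^2$
acts freely, together with an increasing Borel map
\[
 \Phi:\{0,1\}^I\to\{0,1\}^{E(L)}
\]
that commutes with translations. Under $\Pr_p$ the {\em bits} $x_i$, $i\in I$,
are independent, each equal to $1$ with probability $p$, and $\omega=\Phi(x)$.
The model is {\em non-degenerate} if $0<\Pr_{1/2}(e\text{ is open})<1$ for each
edge $e$. It is {\em self-dual} if some isometry of the plane (a translation,
for example) maps $L^*$ onto $L$ and, under $\Pr_{1/2}$, carries the law of
$\omega^*$ to that of $\omega$. It has {\em finite range} if the state of each
edge depends on finitely many bits. Taking the origin to be a vertex, let $C_0$
be its open cluster, and let $\theta(p)=\Pr_p(|C_0|=\infty)$.

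\begin{theorem}\label{th_main}
There is an absolute constant $c>0$ such that the following hold for every
non-degenerate self-dual monotone model on a plane lattice.
\begin{enumerate}
\item[(i)] $\theta(p)>0$ if and only if $p>1/2$.
\item[(ii)] If $p<1/2$, then $\Pr_p(|C_0|\ge n)\le n^{-c(1/2-p)}$ for all
sufficiently large $n$.
\item[(iii)] If $p<1/2$ and the model has finite range, then there is an $a>0$
such that $\Pr_p(|C_0|\ge n)\le e^{-an}$ for all sufficiently large $n$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c_odd}
Let $\psi:\{-1,+1\}^{\hZs}\to\{-1,+1\}$ be an increasing Borel function with
$\psi(-v)=-\psi(v)$ almost surely when $p=1/2$. Open the edge of $\Z^2$ with
midpoint $m$ if $\psi((v_{m+x})_x)=+1$. Then the conclusions of
Theorem~\ref{th_main} hold.
\end{corollary}

Indeed, at $p=1/2$ each edge is open with probability $1/2$, and changing the
sign of $v$ and translating by $(1/2,1/2)$ shows that the model is self-dual.
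The corollary contains Theorem~17 of~\cite{BR}. It applies, for instance,
to~\eqref{maj} with any non-negative summable weights for which ties have
probability zero at $p=1/2$.

There is a folklore conjecture, discussed in~\cite{BRpoly}, that every
reasonable self-dual planar model is critical; Theorem~\ref{th_main} proves one
precise form of it. Earlier results fall into two groups. The first dispenses
with symmetry, but relies on independence or on a specific local structure.
This group includes independent percolation on lattices, by the theorems of
Menshikov~\cite{Men} and Sheffield~\cite{Shef}; the polygon configurations
of~\cite{BRpoly}; and the random-cluster model, treated by Duminil-Copin,
Raoufi and Tassion~\cite{DRT} using decision trees. Decision trees also apply
to models with short-range dependence (see Henry and M\"orters~\cite{HM}), and
part (iii) is included mainly to recover the result of~\cite{BR}.

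The second group allows long-range dependence, but needs symmetry.
K\"ohler-Schindler and Tassion~\cite{KT} proved the RSW theorem for all
positively associated measures having the full symmetry group of $\Z^2$. Using
this, Baldasso~\cite{Bal} recently excluded percolation at criticality, under
the same symmetry and a quantitative mixing condition. Muirhead, Rivera and
Vanneuville~\cite{MRV} located the critical level for isotropic Gaussian fields
with a mild rate of decay of correlations, without positive association, and
asked whether symmetry and the rate of decay can be dropped. We do not treat
Gaussian fields, but Theorem~\ref{th_main} answers the corresponding question
for monotone models.

\section{Preliminaries}\label{s_prelim}

By Harris' Lemma~\cite{Harris}, any two increasing events are positively
correlated under $\Pr_p$. Thus the law of $\omega$ is {\em positively
associated}. As $\Z^2$ acts freely on $I$, the measure $\Pr_p$ is also ergodic.
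We quote three further results. The first is Corollary~1.2 of
Talagrand~\cite{Tal}, combined with Russo's formula.

\begin{theorem}\label{th_Tal}
There is an absolute constant $c_0>0$ with the following property. If
$1/4\le r\le3/4$, the increasing event $F$ depends on finitely many bits, and
each bit is pivotal for $F$ with $\Pr_r$-probability at most $\xi$, then
\[
 \frac{d}{dr}\Pr_r(F)\ge c_0\,\Pr_r(F)(1-\Pr_r(F))\log(1/\xi).
\]
\end{theorem}

The second is due to Sheffield~\cite{Shef}; in this form it is Theorem~1.5
of~\cite{DRT}.

\begin{theorem}\label{th_Shef}
There is no translation-invariant, positively associated bond percolation
measure on a plane lattice under which, almost surely, each of $\omega$ and
$\omega^*$ has exactly one infinite cluster.
\end{theorem}

The third is Lemma~4 of~\cite{BR}. A site percolation measure is
{\em $k$-dependent} if sets of sites at distance at least $k$ have independent
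states.

\begin{lemma}\label{l_kdep}
For each $k$ there is a $p_1>0$ such that, in any $k$-dependent site
percolation on $\Z^2$ in which every site is open with probability at most
$p_1$, the size of the cluster of the origin has an exponential tail.
\end{lemma}

From now on a {\em path} is a polygonal curve in the drawing of $L$ (or of
$L^*$). It may intersect itself, and may begin or end inside an edge. It is
{\em open} if it lies in the union of the open edges. For a linear functional
$f$, the {\em $f$-range} of a set $P$ is $f(P)$, and $|P|_f$ is the length of
this interval. A {\em lengthwise crossing} of a rectangle is a path in it
joining its two short sides. We need two standard topological facts.

\begin{lemma}\label{l_top}
(i) Let $f,g$ be linear coordinates, and let $P$, $P'$ be compact
path-connected sets. If the $f$-range of $P$ contains that of $P'$, and the
$g$-range of $P'$ contains that of $P$, then $P$ meets $P'$.

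(ii) Let $Q$ be a rectangle centred at the origin whose width $w$ is
sufficiently large in terms of $L$. Then either $Q$ has a dual-open lengthwise
crossing, or $2Q$ contains an open path whose projection onto the direction of
the short sides has length at least $w/2$.
\end{lemma}

Part (i) says that horizontal and vertical crossings of a rectangle meet. Part
(ii) is the usual duality between crossings, applied to a rectangle that is
longer and narrower than $Q$ by a constant depending on $L$.

A {\em box} is a closed rectangle $R$ centred at the origin, with any
orientation and any aspect ratio. We write $\ell\ge w$ for its length and
width, and $A=\ell w$ for its area. By {\em $R$-coordinates} we mean the linear
coordinates in which $R=[-1/2,1/2]^2$, with the first axis along the length of
$R$. Norms of functionals, and determinants, are computed in $R$-coordinates.
Note that in these coordinates every point is within distance $1/w$ of an
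integer vector.

\section{Sharp thresholds in the infinite lattice}\label{s_sharp}

In~\cite{BR}, a crossing event is made symmetric by passing to a torus. This is
not available for a general rule $\Phi$. Instead we show that a suitable union
of translates of any event is almost symmetric, and that this suffices. A
different use of translation invariance to obtain sharp thresholds appears
in~\cite{MRV}. We write $\tau_z$ for translation by $z$.

\begin{lemma}\label{l_sharp}
There are absolute constants $c_1>0$ and $N_0$ such that, if
$E\subset\{0,1\}^I$ is an increasing Borel set, $z$ is a non-zero integer
vector, $N\ge N_0$ and $1/4\le p<q\le3/4$, then
\[
 \Pr_p(E)\Bigl(1-\Pr_q\Bigl(\bigcup_{|j|\le N}\tau_{jz}E\Bigr)\Bigr)
 \le N^{-c_1(q-p)}.
\]
\end{lemma}

\begin{proof}
Suppose first that $E$ is non-trivial and depends on finitely many bits. Put
$\tau=\tau_z$, $E_n=\bigcup_{|j|\le n}\tau^jE$ and $K=\lfloor\sqrt N/2\rfloor$.
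The $2K$ events
\[
 E_{2mK}\setminus E_{2(m-1)K},\qquad 1\le m\le 2K,
\]
are disjoint, so for each $r$ at least $K$ of them have $\Pr_r$-probability at
most $1/K$. Hence we may fix an $m$ for which this bound holds on a set
$J\subset[p,q]$ of values of $r$ of measure at least $(q-p)/2$. Let
$F=E_{(2m-1)K}$, so $E\subset F\subset E_N$.

Let $r\in J$. For $0\le j\le K$, the event $\tau^jF$ lies between
$E_{2(m-1)K}$ and $E_{2mK}$, so $\|1_F-1_{\tau^jF}\|\le K^{-1/2}$ in
$L^2(\Pr_r)$. The functions $\chi_i=(x_i-r)/\sqrt{r(1-r)}$ are orthonormal. Fix
$i$, and let $\alpha=\langle1_F,\chi_i\rangle$. Then
\[
 \langle 1_F,\chi_{\tau^ji}\rangle
 \ge\langle 1_{\tau^jF},\chi_{\tau^ji}\rangle-K^{-1/2}
 =\alpha-K^{-1/2}\qquad(1\le j\le K).
\]
The indices $\tau^ji$ are distinct, so Bessel's inequality gives
$\alpha\le2K^{-1/2}$. As $F$ is increasing, $\alpha$ is $\sqrt{r(1-r)}$ times
the probability that $i$ is pivotal. This probability is therefore at most
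$5K^{-1/2}\le N^{-1/5}$.

By Theorem~\ref{th_Tal}, the increasing function
$\log(\Pr_r(F)/(1-\Pr_r(F)))$ has derivative at least $(c_0/5)\log N$ on $J$.
Integrating, $\Pr_p(F)(1-\Pr_q(F))\le N^{-c_1(q-p)}$ with $c_1=c_0/10$, as
required.

A compact increasing set is the intersection of a decreasing sequence of
increasing events that depend on finitely many bits. Such intersections commute
with finite unions, so the inequality holds for compact increasing sets.
Finally, by inner regularity, an increasing Borel set $E$ contains a compact
set of $\Pr_p$-measure arbitrarily close to $\Pr_p(E)$. The up-set generated by
this compact set is compact and contained in $E$, and the result follows.
\end{proof}

\section{A weak RSW theorem without symmetry}\label{s_rsw}

Without symmetry, open paths might all run along parallel lines, and then
nothing can be glued. We show that if paths are not flat, then they can be
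glued at a small polynomial cost.

An {\em $\eta$-cross} for a box $R$ consists of linear functionals $f,g$ of
norm at most $1/\eta$ with $|\det(f,g)|\ge\eta$, and numbers $a,b\ge0$. To it
we associate two events:
\begin{itemize}
\item[$W$:] some open path $P\subset\eta^{-1}R$ has $|P|_f\ge a+\eta$ and
$|P|_g\le b$;
\item[$T$:] some open path $P\subset\eta^{-1}R$ has $|P|_f\le a$ and
$|P|_g\ge b+\eta$.
\end{itemize}
The {\em probability} of the cross is the smaller of the probabilities of $W$
and $T$.

\begin{theorem}\label{th_rsw}
Given $\delta,\kappa>0$ there is an $\eta>0$, and given also $L$ and $\rho>0$
there are $w_0$ and $c'>0$, such that the following holds. Let $\Pr$ be a
translation-invariant, positively associated bond percolation measure on $L$ in
which each edge is open with probability at least $\rho$. Let $R$ be a box of
area $A$ and width at least $w_0$, and let $\pi$ be the probability that $10R$
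contains an open path whose convex hull has area at least $\kappa A$. Then $R$
has an $\eta$-cross of probability at least $c'\pi^3A^{-\delta}$.
\end{theorem}

The proof rests on an alternative. Suppose that two paths, one displaced to the
left and one to the right, both meet a small obstacle. A slightly taller path
between them must meet either one of these paths, in which case we have glued
two paths together, or the obstacle. This is modelled on the quasi-crossings
and the cascading argument of K\"ohler-Schindler and Tassion~\cite{KT}. They
keep the obstacle fixed and pass through all scales, using symmetry at each
one. We stay at a single scale and shrink the obstacle instead, reaching
bounded size in a bounded number of steps.

\begin{proof}
Set
\[
 k=\lceil4/\delta\rceil,\qquad h=\frac1{4k},\qquad
 \mu=\frac{h}{40(k+1)},\qquad \eps=\frac{\mu}{100}.
\]
Unless stated otherwise, `bounded' means bounded in terms of $\delta$ and
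$\kappa$. We may assume that $\pi>0$.

\smallskip\noindent{\em Choosing coordinates.}
Work in $R$-coordinates, and let $\Gamma\subset10R$ be a path whose convex hull
has area at least $\kappa$. Let $\Gamma_0$ be an initial segment whose hull has
area exactly $\kappa/50$. Choose $q_0,q_1,q_2\in\Gamma_0$ spanning a triangle
of maximal area $\Delta$. By maximality $\Gamma_0$ lies in a triangle of area
$4\Delta$, so $\kappa/200\le\Delta\le\kappa/50$.

Take affine coordinates in which $q_0,q_1,q_2$ are $(0,0)$, $(1,0)$, $(0,1)$.
The linear part of this change of coordinates and its inverse have bounded
norm. By maximality, $\Gamma_0\subset[-1,1]^2$. The square $[-2,2]^2$ has area
$32\Delta<\kappa$, so $\Gamma$ leaves it. Thus, as we extend $\Gamma_0$ along
$\Gamma$, its width or its height eventually increases by $1$. Exchanging $q_1$
and $q_2$ if necessary, we may assume that the height increases by
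$2(k+1)\mu=h/20$ no later than the width does. So $\Gamma$ has initial segments
$\Gamma_0\subset\dots\subset\Gamma_{k+1}$ such that the height of $\Gamma_i$
exceeds that of $\Gamma_0$ by exactly $2i\mu$, while its width exceeds that of
$\Gamma_0$ by at most $h/20$.

Classify the paths $\Gamma$ by the approximate positions of the $q_j$ and of
the bounding rectangles of the $\Gamma_i$. A bounded number of classes suffices
to ensure that, in the coordinates of any one member of a class, these data
agree to within $\eps/2$ for all its members. For some class, the probability
that it contains an open path is at least $\pi'$, where $\pi/\pi'$ is bounded.
Fix this class and one member $\Gamma^*$, and let $f,g$ be the linear parts of
the coordinates of $\Gamma^*$. From now on we use the coordinates $(f,g)$, with
the maximum norm. If $w_0$ is large, every point is within $\eps/2$ of an
integer vector.

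For each $i$, translate all the segments $\Gamma_i$ from our class by one
integer vector, chosen to bring the centre of the bounding rectangle of
$\Gamma_i^*$ within $\eps/2$ of the origin. We obtain families of paths
$\cG_0,\dots,\cG_{k+1}$, and numbers $s,t,x_0,y_0$, such that, with
$t_i=t+i\mu$:
\begin{enumerate}
\item[(a)] each $\cG_i$ contains an open path with probability at least $\pi'$;
\item[(b)] if $P\in\cG_i$, then the ends of the $f$-range of $P$ are within
$h/20$ of $\pm s$, and the ends of its $g$-range are within $\eps$ of
$\pm t_i$;
\item[(c)] every $P\in\cG_0$ passes within $\eps$ of both points
$(x_0\pm1/2,y_0)$.
\end{enumerate}
By (b), each path in $\cG_{k+1}$ has $|P|_f\le2s+0.1h$ and
$|P|_g\ge2t_k+2\mu-2\eps$. This gives the event $T$. It therefore suffices to
show that, with probability at least $c'\pi^3A^{-4/k}$, a bounded multiple of
$R$ contains an open path $P$ with
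\begin{equation}\label{wide}
 |P|_f\ge2s+0.8h\qquad\text{and}\qquad|P|_g\le2t_k+20\eps.
\end{equation}
We then have an $\eta$-cross with $a=2s+0.1h$ and $b=2t_k+20\eps$, for some
$\eta=\eta(\delta,\kappa)$.

\smallskip\noindent{\em The obstacles.}
Choose $\beta=\beta(\delta,\kappa)\le1$ so that $\beta R\subset[-\eps,\eps]^2$,
and take $w_0\ge2/\beta$. For $0\le i\le k$, let $D_i$ be the box with the same
axes as $R$ whose Euclidean side lengths are
\[
 \max\{\beta\ell A^{-i/k},2\}\qquad\text{and}\qquad
 \max\{\beta wA^{-i/k},2\}.
\]
Thus $D_0=\beta R$, the boxes decrease, and $D_k$ is a $2$ by $2$ square. Any
translate of $D_i/4$ lies in an integer translate of $D_i$. So there is an $N$,
with $N/A^{2/k}$ bounded, such that each $D_i$ with $i<k$ can be covered by $N$
integer translates of $D_{i+1}$, and any translate of $[-\eps,\eps]^2$ by $N$
integer translates of $D_0$.

Put $e_i=1/2-ih$, so $e_k=1/4$, and consider the following statement.
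\begin{itemize}
\item[$(H_i)$] For each sign there is an integer vector $z_i^\pm$ within
$3\eps$ of $(x_0\pm e_i,y_0)$ such that, with probability at least $\pi'/(2N)$,
some open path in $\cG_i$ meets $D_i+z_i^\pm$.
\end{itemize}
By (a), (c) and the union bound, $(H_0)$ holds. We show that if $i<k$ and
$(H_i)$ holds, then either $(H_{i+1})$ holds or the proof is complete.

Fix a sign, let $z$ be an integer vector within $\eps$ of
$(x_0\pm e_{i+1},y_0)$, and set $D=D_i+z$. Suppose first that, with probability
at least $\pi'/2$, some open path in $\cG_{i+1}$ meets $D$. Cover $D$ by at
most $N$ integer translates of $D_{i+1}$ that meet it; their centres are within
$2\eps$ of $z$. By the union bound, one of them is as required by $(H_{i+1})$
for this sign.

Otherwise, by (a), with probability at least $\pi'/2$ some open path in
$\cG_{i+1}$ avoids $D$. This event is increasing. By $(H_i)$, translation
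invariance and positive association, with probability at least
$(\pi'/2)(\pi'/2N)^2$ there are open paths
\[
 P\in\cG_{i+1},\qquad P^+\in\cG_i+z-z_i^+,\qquad P^-\in\cG_i+z-z_i^-,
\]
such that $P$ avoids $D$, while $P^+$ and $P^-$ both meet $D$. Whichever sign
was fixed,
\[
 f(z-z_i^+)\le-h+4\eps,\qquad f(z-z_i^-)\ge h-4\eps,\qquad
 |g(z-z_i^\pm)|\le4\eps.
\]
By (b), $P^+$ reaches $f\le-s-0.9h$ and $P^-$ reaches $f\ge s+0.9h$, whereas
$|f|\le s+0.05h$ on $P$. On the path-connected set $S=P^+\cup D\cup P^-$ we
have $|g|\le t_i+7\eps<t_{i+1}-\eps$, so the $g$-range of $P$ contains that of
$S$. By Lemma~\ref{l_top}(i), $P$ meets $S$. As $P$ avoids $D$, it meets $P^+$
or $P^-$. A path tracing out the union of these two intersecting paths has
$|\cdot|_f\ge2s+0.85h$ and $|\cdot|_g\le2t_{i+1}+2\eps$. It
satisfies~\eqref{wide}, and we are done.

We may therefore assume $(H_k)$. Let $D=D_k+z_k^+$. The edges meeting $D$ lie
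in a connected subgraph $G$ of $L$ whose number of edges is bounded in terms of
$L$. If $w_0$ is large, $G$ lies within $\eps$ of $D$. By positive association,
with probability at least $\rho^{e(G)}(\pi'/2N)^2$ all edges of $G$ are open,
and $D$ is met by an open path in $\cG_k$ and by an open path in
$\cG_k+z_k^+-z_k^-$. The vector $z_k^+-z_k^-$ is within $6\eps$ of $(1/2,0)$.
Hence the union of these two paths and $G$ is traced out by an open path
satisfying~\eqref{wide}.
\end{proof}

\section{Percolation in self-dual models}\label{s_main}

Throughout this section we fix a non-degenerate self-dual monotone model.

\subsection{Choosing the shape of the box}

Squares need not be adapted to the model, and the appropriate shape may change
with the scale. We find it by an extremal choice.

\begin{lemma}\label{l_shape}
For every $\delta>0$ there is an $\eta>0$ with the following property. Given
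$w_1$, for all sufficiently large $A$ there is a box of area $A$ and width at
least $w_1$ having an $\eta$-cross of $\Pr_{1/2}$-probability at least
$A^{-\delta}$.
\end{lemma}

\begin{proof}
Let $\kappa=10^{-6}$. We shall apply Theorem~\ref{th_rsw} with $\delta/2$ in
place of $\delta$. We may assume that $w_1\ge w_0$, and that $w_1$ is large in
terms of $L$.

Call an integer $j\ge1$ {\em good} if $2^{-j}\sqrt A\ge w_1$ and some
$2^j\sqrt A$ by $2^{-j}\sqrt A$ rectangle, in any position and orientation, has
an open lengthwise crossing with probability at least $1/2$. Let $j$ be the
largest good integer, and let $R$ be the box that is a translate of such a
rectangle. If no integer is good, set $j=0$ and let $R$ be a square box of area
$A$.

We claim that there is a $\pi_0>0$, independent of $A$, such that for every
functional $\phi$ of norm $1$,
\begin{equation}\label{alldir}
 \Pr_{1/2}\bigl(\text{some open path $P\subset10R$ has }
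 |P|_\phi\ge1/10\bigr)\ge\pi_0.
\end{equation}
Let $\sigma$ be the slope of the kernel of $\phi$ in $R$-coordinates. If
$j\ge1$ and $|\sigma|>2$, then a lengthwise crossing of a translate of $R$ has
$|P|_\phi\ge1/\sqrt5$, and \eqref{alldir} follows from the choice of $R$.

Otherwise, let $Q$ be the $2\ell$ by $w/2$ box whose long sides are parallel to
the kernel of $\phi$. Since $j=0$ or $|\sigma|\le2$, we have $2Q\subset10R$.
Consider the event that $2Q$ contains an open path whose projection across $Q$
has Euclidean length at least $w/4$. Such a path has
$|P|_\phi\ge1/(4\sqrt5)>1/10$. If $w<2w_1$, the event can be ensured by opening
$O(w_1)$ given edges, so its probability is bounded below, by non-degeneracy
and Harris' Lemma. If $w\ge2w_1$, then, as $j+1$ is not good, every rectangle
congruent to $Q$ has an open lengthwise crossing with probability less than
$1/2$. By self-duality, $Q$ has a dual-open lengthwise crossing with
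probability less than $1/2$. So our event has probability at least $1/2$, by
Lemma~\ref{l_top}(ii). This proves~\eqref{alldir}.

Work in $R$-coordinates, and call a path {\em flat} if its convex hull has area
less than $\kappa$. If $10R$ contains an open path that is not flat with
probability at least $\pi_0/2$, then Theorem~\ref{th_rsw} completes the proof.
So we may assume that~\eqref{alldir} holds for flat paths, with $\pi_0/2$ in
place of $\pi_0$.

Each path in question has diameter between $1/10$ and $15$. Being flat, it lies
in a strip of width $20\kappa$ parallel to a diameter. Hence
$|P|_f\le21\kappa$ for some $f$ in a fixed finite set of functionals of norm
$1$. Taking any $\phi$ and using the union bound, we find an $f$ such that,
with probability bounded below, some open path $P_1\subset10R$ has diameter at
least $1/10$ and $|P_1|_f\le21\kappa$. Taking $\phi=f$, we find a $g$ such
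that, with probability bounded below, some open path $P_2\subset10R$ has
$|P_2|_f\ge1/10$ and $|P_2|_g\le21\kappa$.

The existence of $P_2$ gives $1/10\le21\kappa+15|\det(f,g)|$, so
$|\det(f,g)|\ge1/200$. It follows that
\[
 |P_1|_g\ge(1/10-21\kappa)/200-21\kappa\ge4\cdot10^{-4}.
\]
Thus $f$, $g$ and $a=b=21\kappa$ form a $10^{-4}$-cross whose probability is
bounded below independently of $A$.
\end{proof}

\subsection{Away from the self-dual point}

Increasing $p$ makes both events of a cross so likely that many translates of
them hold at once. Similar sprinkling arguments are used in~\cite{MRV}.

\begin{lemma}\label{l_cycle}
Let $p=1/2+\eps$, where $0<\eps\le1/4$. There is an $M$ with the following
property. Given $w_1$, for all sufficiently large $A$ there is a box $R$ of
area $A$ and width at least $w_1$ such that, with $\Pr_p$-probability at least
$1-A^{-c_1\eps/7}$, there is an open cycle in $MR$ that surrounds $R$ and whose
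open cluster has convex hull of area greater than $2M^2A$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l_shape} with $\delta=c_1\eps/12$, and use the coordinates
$(f,g)$ of the resulting $\eta$-cross, with the maximum norm. Here `bounded'
means bounded in terms of $\eta$, and $C$ denotes a suitable bounded constant.
Increasing $w_1$, we may assume that every point is within $\eta/100$ of an
integer vector.

Classify the paths witnessing $W$ according to the square of side $\eta/10$
containing the centre of their bounding rectangle. By the union bound and
translation invariance, the following event $W_0$ has $\Pr_{1/2}$-probability
at least $A^{-\delta}/C$: there is an open path $P\subset CR$ with
$|P|_f\ge a+\eta$ and $|P|_g\le b$, whose bounding rectangle has its centre
within $0.06\eta$ of the origin.

By Minkowski's theorem, $2A^{-1/2}R$ contains a non-zero integer vector $z$.
Let $N=\lfloor A^{1/4}\rfloor$. For large $A$, the vectors $jz$ with $|j|\le N$
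have norm at most $\eta/100$. So each $\tau_{jz}W_0$ implies the event $W'$
that $2CR$ contains an open path whose $f$-range contains
$[-a/2-0.4\eta,\,a/2+0.4\eta]$ and on which $|g|\le b/2+0.1\eta$. By
Lemma~\ref{l_sharp},
\[
 1-\Pr_p(W')\le CA^{\delta}N^{-c_1\eps}=O(A^{-c_1\eps/6}).
\]
The same bound holds for the event $T'$ defined by exchanging $(f,a)$ with
$(g,b)$. By Lemma~\ref{l_top}(i), if the integer vectors $u$ and $u'$ are
within $\eta/4$, then any path witnessing $\tau_uW'$ meets any path witnessing
$\tau_{u'}T'$.

For each point of the grid $(\eta/10)\Z^2$ in a large square $[-t,t]^2$, choose
an integer vector $u$ within $\eta/100$ of it. If $t$ is bounded, then with
probability at least $1-A^{-c_1\eps/7}$ all the events $\tau_uW'$ and
$\tau_uT'$ hold. All their witnesses then lie in one open cluster. Following
the grid around the boundary of $[-t_0,t_0]^2$, where $t_0\le t$, we obtain a
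closed open path that stays within a bounded distance of the moving grid point.
For a suitable bounded $t_0$, this path avoids $R$ and winds once around it. It
therefore contains a cycle surrounding $R$, which lies in $MR$ for some bounded
$M$. Having fixed $M$, choose $t$ so large that the convex hull of the
witnesses must have area greater than $2M^2A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_main} for $p\ne1/2$]
Let $p>1/2$; by monotonicity we may take $p\le3/4$. Apply Lemma~\ref{l_cycle}
with $A=2^j$. By the Borel--Cantelli Lemma, almost surely the cycle $S_j$
described there exists for all large $j$. Suppose that $S_j$ and $S_{j+1}$ lie
in different clusters. Both surround the origin, so one lies inside the other,
together with its whole cluster. The convex hull of that cluster has area at
most $M^22^{j+1}$, a contradiction. Hence the $S_j$ with $j$ large all lie in
one cluster, which is infinite. By non-degeneracy and Harris' Lemma,
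$\theta(p)>0$.

Now let $p<1/2$, and put $\eps=\min\{1/2-p,1/4\}$. The map
$x\mapsto\Phi(1-x)^*$ is a non-degenerate self-dual monotone model on $L^*$.
Apply Lemma~\ref{l_cycle} to this model. With $\Pr_p$-probability at least
$1-A^{-c_1\eps/7}$, a dual-open cycle in $MR$ surrounds $R$, and then
$C_0\subset MR$. As $MR$ contains $O(A)$ vertices, taking $A$ to be a small
multiple of $n$ gives (ii), with $c=c_1/15$. In particular, $\theta(p)=0$.

For (iii), note that in a model of finite range there is an $r$ such that edges
at distance more than $r$ depend on disjoint sets of bits. Take $w_1$ much
larger than $r$, $1$ and the diameters of the edges. Tile the plane with
translates of $R/2$, and for each tile let $u$ be an integer vector nearest to
its centre, so that the tile lies in $R+u$. Call the tile {\em bad} if no
dual-open cycle in $MR+u$ surrounds $R+u$. The bad tiles form a $k$-dependent
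site percolation on $\Z^2$, where $k$ depends only on $M$. Fix $A$ so large
that Lemma~\ref{l_kdep} applies. If $C_0$ has more vertices than any translate
of $MR$ contains, then every tile meeting the drawing of $C_0$ is bad. These
tiles form a connected set including a tile containing the origin, and their
number is at least a constant times $|C_0|$. So Lemma~\ref{l_kdep} gives (iii).
\end{proof}

\subsection{At the self-dual point}

To apply Theorem~\ref{th_Shef} we need the infinite cluster to be unique. The
theorem of Burton and Keane~\cite{BK} does not apply, since changing one bit
may change infinitely many edges. Instead we count the clusters that meet the
boundary of a square, in the spirit of Aizenman, Kesten and Newman~\cite{AKN},
and perturb $p$ by an amount of order $1/n$ in a square of side $n$, in the
spirit of Aizenman and Wehr~\cite{AW}.

\begin{lemma}\label{l_unique}
In any non-degenerate monotone model on a plane lattice, $\Pr_{1/2}$-almost
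surely there is at most one infinite open cluster.
\end{lemma}

\begin{proof}
Suppose not. Then there are vertices $u,u'$ such that the event $D$ that they
lie in distinct infinite clusters has positive probability. Let $E$ be the
event that a fixed path from $u$ to $u'$ is open; this also has positive
probability. By the martingale convergence theorem, there is an assignment of
values to a finite set $J$ of bits given which $E$ has probability greater than
$1-\Pr_{1/2}(D)$. As $E$ is increasing, we may take all these values to be $1$.
So, with positive probability, $D$ holds but setting the bits in $J$ to $1$
connects $u$ to $u'$.

Raise these bits one at a time, and consider the step at which $u$ and $u'$
become connected. Setting finitely many bits to $1$ gives a law that is
absolutely continuous with respect to $\Pr_{1/2}$. Hence, for some $i\in J$,
the following event $G$ has probability $\gamma>0$: the vertices $u,u'$ lie in
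distinct infinite clusters when $x_i$ is set to $0$, and in the same cluster
when $x_i$ is set to $1$.

Let $Z_n=\Z^2\cap[-n,n]^2$, and let $X$ be the number of open clusters
containing an end of an edge that meets the boundary of $[-2n,2n]^2$. Then $X$
is a decreasing function of the bits, and $0\le X\le Cn$, with $C$ depending
only on $L$. If $n$ is large, $z\in Z_n$ and $\tau_zG$ holds, then changing the
bit $\tau_zi$ from $0$ to $1$ decreases $X$ by at least $1$.

Fix $t_0=C/\gamma$. For $0\le t\le t_0$, let $\E^{(t)}$ denote expectation in
the product measure in which the bits $\tau_zi$, $z\in Z_n$, have parameter
$1/2+t/n$, and all others have parameter $1/2$. Let $Y$ be the proportion of
$z\in Z_n$ for which $\tau_zG$ holds. By Russo's formula,
\begin{equation}\label{russo}
 -\frac{d}{dt}\E^{(t)}X\ge\frac{|Z_n|}{n}\,\E^{(t)}Y\ge4n\,\E^{(t)}Y.
\end{equation}
By the ergodic theorem, $Y\to\gamma$ in $L^2(\Pr_{1/2})$ as $n\to\infty$. The
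density of the perturbed measure with respect to $\Pr_{1/2}$ has second moment
$(1+4t^2/n^2)^{|Z_n|}\le e^{36t^2}$. By the Cauchy--Schwarz inequality,
$\E^{(t)}Y\to\gamma$ uniformly on $[0,t_0]$. Integrating~\eqref{russo} now
gives $Cn\ge(4-o(1))\gamma t_0n=(4-o(1))Cn$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_main} for $p=1/2$]
If $\theta(1/2)>0$, then by ergodicity and Lemma~\ref{l_unique} there is almost
surely exactly one infinite cluster in $\omega$. By self-duality the same is
true of $\omega^*$. This contradicts Theorem~\ref{th_Shef}.
\end{proof}

\section{Two examples}\label{s_ex}

\subsection{Polynomial decay is best possible}

Let $0<\eps\le1/100$. We construct a rule as in Corollary~\ref{c_odd} such
that, at $p=1/2-\eps$,
\begin{equation}\label{lower}
 \Pr_p(|C_0|\ge n)\ge n^{-10\eps}\qquad\text{for all large }n.
\end{equation}
Thus Theorem~\ref{th_main}(ii) is sharp apart from the value of $c$. Moreover,
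the expected cluster size can be infinite below the critical probability.

Let $\lambda=(1/2+2\eps)^{-1}$ and $\ell_k=\lfloor\lambda^k\rfloor$. Order the
pairs $(k,j)$ with $k\ge1$ and $0\le j<\ell_k$ lexicographically. For the edge
with midpoint $m$, the pair $(k,j)$ {\em votes} $+1$ or $-1$ if $v$ takes that
value at all the points $m+(-j,i)$, $0\le i<k$, and otherwise abstains. Open
the edge if some pair votes $+1$ and no later pair votes $-1$. This rule is
increasing. The pair $(1,0)$ always votes, and at $p=1/2$ almost surely only
finitely many pairs do. The last vote then decides, so the rule is almost
surely odd.

Let $p=1/2-\eps$, let $k$ be large, and consider the edges with midpoints
$(1/2+t,0)$, $0\le t<\ell_k/2$. With probability at least $\ell_kp^k/4$ there
is a column of $k$ signs $+1$ based at one of the points $(1/2-j,0)$,
$0\le j<\ell_k/2$. It gives each of our edges a vote $+1$ at level $k$. The
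probability that any of these edges receives a vote $-1$ at a level $k'\ge k$
is at most $\sum_{k'\ge k}2\ell_{k'}(1/2+\eps)^{k'}<1/2$. By Harris' Lemma,
$\Pr_p(|C_0|\ge\ell_k/2)\ge\ell_kp^k/8$. Since
$\lambda p\ge\lambda^{-9.5\eps}$, this implies~\eqref{lower}.

\subsection{Models that are not self-dual}

For independent percolation on a plane lattice, there is only one value of $p$
at which neither $\omega$ nor $\omega^*$ percolates. Theorem~\ref{th_main}
shows that the same is true for non-degenerate self-dual monotone models. It
fails for general monotone models.

Let $k_j=10^j$ and $\ell_j=\lfloor1.6^{k_j}\rfloor$ for $j\ge1$. Give each edge
of $\Z^2$ one bit, and each pair $(z,j)$ with $z\in\Z^2$ its own $k_j$ bits. If
$j$ is odd and these $k_j$ bits are all $1$, call the boundary of
$z+[-\ell_j,\ell_j]^2$ a {\em frame of level $j$}. If $j$ is even and they are
all $0$, use this name for the dual cycle obtained by translating the same
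boundary by $(1/2,1/2)$. Open an edge if it lies on an odd frame and is crossed
by no even frame of higher level, or if its own bit is $1$ and it is crossed by
no even frame. This is a non-degenerate monotone model.

Let $0.45\le p\le0.55$. The probability that no frame of level $j$ has
$z\in[-\ell_j/2,\ell_j/2]^2$ is at most $\exp(-\ell_j^2\,0.45^{k_j})$. The
probability that some frame of higher level meets $[-2\ell_j,2\ell_j]^2$ is
\[
 O\Bigl(\sum_{i>j}\ell_j\ell_i\,0.55^{k_i}\Bigr)=O(0.45^{k_j}).
\]
Both bounds are summable in $j$. So almost surely, for all large $j$, the
square $[-\ell_j/4,\ell_j/4]^2$ is surrounded by an open cycle if $j$ is odd,
and by a dual-open cycle if $j$ is even. Hence neither $\omega$ nor $\omega^*$
percolates for any $p\in[0.45,0.55]$.

\begin{thebibliography}{99}

\bibitem{AKN} M.~Aizenman, H.~Kesten and C.M.~Newman, Uniqueness of the
infinite cluster and continuity of connectivity functions for short and long
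range percolation, {\em Comm. Math. Phys.} {\bf 111} (1987), 505--531.

\bibitem{AW} M.~Aizenman and J.~Wehr, Rounding effects of quenched randomness
on first-order phase transitions, {\em Comm. Math. Phys.} {\bf 130} (1990),
489--528.

\bibitem{Bal} R.~Baldasso, No infinite clusters at criticality for
two-dimensional dependent percolation under abstract hypotheses,
arXiv:2607.13308.

\bibitem{BR} B.~Bollob\'as and O.~Riordan, Sharp thresholds and percolation in
the plane, {\em Random Structures Algorithms} {\bf 29} (2006), 524--548.

\bibitem{BRpoly} B.~Bollob\'as and O.~Riordan, Percolation on self-dual polygon
configurations, arXiv:1001.4674.

\bibitem{BK} R.M.~Burton and M.~Keane, Density and uniqueness in percolation,
{\em Comm. Math. Phys.} {\bf 121} (1989), 501--505.

\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion, Sharp phase
transition for the random-cluster and Potts models via decision trees,
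{\em Ann. of Math.} {\bf 189} (2019), 75--99.

\bibitem{Harris} T.E.~Harris, A lower bound for the critical probability in a
certain percolation process, {\em Proc. Cambridge Philos. Soc.} {\bf 56}
(1960), 13--20.

\bibitem{HM} O.~Henry and P.~M\"orters, Sharp phase transition for percolation
with short-range dependencies, arXiv:2607.14993.

\bibitem{Kesten} H.~Kesten, The critical probability of bond percolation on the
square lattice equals $1/2$, {\em Comm. Math. Phys.} {\bf 74} (1980), 41--59.

\bibitem{KT} L.~K\"ohler-Schindler and V.~Tassion, Crossing probabilities for
planar percolation, {\em Duke Math. J.} {\bf 172} (2023), 809--838.

\bibitem{Men} M.V.~Menshikov, Coincidence of critical points in percolation
problems, {\em Soviet Math. Dokl.} {\bf 33} (1986), 856--859.

\bibitem{MRV} S.~Muirhead, A.~Rivera and H.~Vanneuville, The phase transition
for planar Gaussian percolation models without FKG, with an appendix by
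L.~K\"ohler-Schindler, arXiv:2010.11770.

\bibitem{Shef} S.~Sheffield, {\em Random Surfaces}, Ast\'erisque {\bf 304}
(2005).

\bibitem{Tal} M.~Talagrand, On Russo's approximate zero-one law,
{\em Ann. Probab.} {\bf 22} (1994), 1576--1587.

\end{thebibliography}
\end{document}
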